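\documentclass[preprint,10pt]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,booktabs,enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\operatorname{Inf}}

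\begin{document}
\begin{frontmatter}

\title{A nearly Gaussian bound for three-dimensional non-divergence\\
advection--diffusion with random defects of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the advection--diffusion operator
\[
 Lu=-a:D^2u+b\cdot\nabla u
\]
when an independent local defect is placed in every cell of a periodic medium. The coefficients
are uniformly elliptic and H\"older continuous, and their law has the symmetries of the cube. The
defects need not be small, rare, incompressible or of gradient type. We prove that in dimension
three, and in all higher dimensions, the diffusion $Z$ generated by $-L$ satisfies
\[
 P\Bigl(\sup_{s\le t}|Z_s|\ge R\Bigr)\le C\exp\Bigl(-c\,\frac{R^2}{t}\Bigl(\frac Rt\Bigr)^{\eps}\Bigr),
 \qquad 1\le R\le t,
\]
for every $\eps>0$. In particular $|Z_t|\le t^{1/2+o(1)}$ almost surely. The exponent $1/2$ is
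optimal, and for general drifts of this kind it was known only at weak disorder. The same bounds
hold for random walks in isotropic, uniformly elliptic, i.i.d.\ environments. The proof uses no
invariant density. It combines a self-averaging estimate, obtained by viewing the trajectory as an
algorithm that reads the medium, with a weak Harnack inequality for averaged solutions.
\end{abstract}

\begin{keyword}
homogenization \sep random defects \sep advection--diffusion \sep random environment \sep
superdiffusion \sep Harnack inequality
\MSC[2020] 35B27 \sep 60K37 \sep 35J15 \sep 60J60
\end{keyword}
\end{frontmatter}

\section{Introduction}

This paper concerns the operator
\begin{equation}\label{eq:op}
 Lu=-a:D^2u+b\cdot\nabla u,\qquad
 a=a^{\rm per}+\sum_{z\in\Z^d}a^{\rm e}_z(\cdot-z),\qquad
 b=b^{\rm per}+\sum_{z\in\Z^d}b^{\rm e}_z(\cdot-z),
\end{equation}
mainly in dimension $d=3$. The defects $(a^{\rm e}_z,b^{\rm e}_z)$ are independent, identically
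distributed and supported in a fixed ball. The coefficients are bounded and H\"older continuous,
and $a$ is uniformly elliptic. As a centering condition, we assume that the law of $(a,b)$ is
invariant under the symmetries of the cube. Nothing is assumed to be small.

For a single defect in a centered periodic medium, Blanc, Le Bris and Lions \cite{BLL} in
dimensions $d\ge3$, and Huang and Ma \cite{HM} in the plane, constructed an invariant density $m$
and a skew-symmetric field $B$ with
\[
 mLu=-\operatorname{div}\bigl((ma-B)\nabla u\bigr).
\]
This identity gives access to the divergence-form theory, and in particular shows that transport
over a distance $R$ takes a time of order $R^2$. When there is a defect in every cell, no such
reduction is known, and even the time scale of the problem is in question. The defects could
conceivably line up into channels that carry mass a distance $t^\nu$ in time $t$, with $\nu>1/2$.
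Power-law superdiffusion does occur for incompressible drifts with long-range correlations
\cite{ABK}.

At weak disorder and for $d\ge3$, diffusive behaviour was proved by Bricmont and Kupiainen
\cite{BK} for lattice walks and by Sznitman and Zeitouni \cite{SZ} for diffusions; see also
\cite{BZ}. These renormalization arguments start from a small perturbation of the Laplacian.
Results without a small parameter use additional structure: zero drift \cite{PV}, reversibility or
incompressibility \cite{KLO}, Dirichlet weights \cite{Sabot}, or five coordinates that do not feel
the medium \cite{BSZ}. For general isotropic i.i.d.\ lattice environments, the recent directional
zero--one law \cite{OAI1,OAI2} and the law of large numbers \cite{Zerner} show that the
displacement is $o(t)$. We know of no better bound in the literature for $d=3$.

We prove that for every $d\ge3$ the displacement is at most $t^{1/2+o(1)}$, with nearly Gaussian
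tails. Two difficulties have to be overcome. The medium may contain traps, so that the Green
function bounds needed for the usual variance estimates are unavailable. Moreover, the particle
need not see a typical medium: it could stay in a thin channel of which spatial averages know
nothing.

The first difficulty is resolved by an $L^1$ argument. In time $T$ a trajectory reads at most $CT$
defects, while the total $L^1$ influence of the defects on a transition probability is at most
$C\sqrt T$. Both bounds hold in every medium, with or without traps. The decision-tree argument of
O'Donnell, Saks, Schramm and Servedio \cite{OSSS} multiplies them, and shows that transition
probabilities become deterministic once the starting point is averaged over a volume much larger
than $T^{3/2}$. In three dimensions this is exactly the volume of a diffusive ball. Thus a
superdiffusive particle would live on scales at which the medium is self-averaging.

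The second difficulty is resolved by a weak Harnack inequality for averaged solutions, with
logarithmic losses. It allows us to replace the position of the particle, with a probability that is
only logarithmically small, by a point spread over a whole cube. Its starting point is a device
from the proof of the directional zero--one law \cite[Section~6]{OAI1}: an independent path is
attached at the endpoint of another, the pair is transferred to a common medium at their first
contact, and the cost is controlled by the running maxima of the posterior law of the endpoint. We
turn this device into an inequality that can be iterated, and spread the iterates by means of
Ruzsa's entropy inequality \cite{Ruzsa,GMT}. If the motion were superdiffusive, the two estimates
together would force the particle to lose its memory on most scales. Loss of memory implies
diffusive scaling, which is a contradiction.

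The result is an upper bound. We prove neither a matching lower bound nor a homogenization theorem.
Section~2 gives the precise statements. Section~3 treats self-averaging and Section~4 the averaged
Harnack inequalities. Section~5 proves the loss of memory and the main theorems.

\section{Assumptions and main results}

We write $|\cdot|$ for the maximum norm and $Q_s=\{z\in\Z^d:|z|\le s\}$. The \emph{site} $[x]$ of
$x\in\R^d$ is the lattice point such that $x\in[x]+[-\frac12,\frac12)^d$. A path visits or leaves a
subset of $\Z^d$ when its site does. The recurring notation is collected below.

\begin{center}
\begin{tabular}{ll}
\toprule
\textbf{Symbol}&\textbf{Meaning}\\
\midrule
$\PP$, $\EE$ & law of the medium $\omega=(\omega_z)_{z\in\Z^d}$ and its expectation\\
$\theta_y$ & translation, $(\theta_y\omega)_z=\omega_{z+y}$\\
$P^\omega_x$, $E^\omega_x$ & law of the process from $x$ in the medium $\omega$\\
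$P$, $E$ & joint law of the medium and of the process from $0$\\
$Z_t$, $X_n$ & diffusion generated by $-L$; discrete-time chain\\
$\sigma_s$ & first time at which the chain leaves $Q_s$\\
$\tau$, $q(s)$ & killing time with rate $\lambda$; the probability $P(\tau<\sigma_s)$\\
\bottomrule
\end{tabular}
\end{center}

\begin{assumption}[Independent local defects]\label{ass:1}
The variables $\omega_z$ are i.i.d.\ with values in a standard Borel space. The coefficients are
jointly measurable, $(a,b)(x+y,\omega)=(a,b)(x,\theta_y\omega)$ for $y\in\Z^d$, and
$(a,b)(x,\omega)$ depends only on the $\omega_z$ with $|z-x|\le\rho_0$. The matrix $a$ is symmetric,
and
\[
 a\ge\Lambda_0^{-1}I,\qquad \|a\|_{C^{0,\gamma}(\R^d)}+\|b\|_{C^{0,\gamma}(\R^d)}\le\Lambda_0 .
\]
Here $\rho_0,\Lambda_0<\infty$ and $\gamma\in(0,1)$ are arbitrary constants.
\end{assumption}

\begin{assumption}[Cubic symmetry]\label{ass:2}
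For every signed permutation matrix $O$, the pair $(O^Ta(O\,\cdot)O,\,O^Tb(O\,\cdot))$ has the same
law as $(a,b)$.
\end{assumption}

\begin{theorem}[Nearly Gaussian bound]\label{thm:main}
Let $d\ge3$ and let Assumptions~\ref{ass:1} and~\ref{ass:2} hold. For every $\eps>0$ there are
$C,c>0$ such that
\begin{equation}\label{eq:main}
 P\Bigl(\sup_{s\le t}|Z_s|\ge R\Bigr)\le C\exp\Bigl(-c\,\frac{R^2}{t}\Bigl(\frac Rt\Bigr)^{\eps}\Bigr)
 \qquad\text{for all }1\le R\le t .
\end{equation}
\end{theorem}

\begin{theorem}[Displacement and approximate correctors]\label{thm:cor}
Under the same hypotheses, for all $\eps>0$ and $1\le p<\infty$,
\[
 \Bigl(E\sup_{s\le t}|Z_s|^p\Bigr)^{1/p}\le Ct^{1/2+\eps}\quad(t\ge1),\qquad
 \lim_{t\to\infty}t^{-1/2-\eps}Z_t=0\quad P\text{-a.s.}
\]
For $0<\lambda\le1$ and $|\xi|\le1$, the bounded solution of
$\lambda\chi_\lambda+L\chi_\lambda=-b\cdot\xi$ satisfies
$\|\chi_\lambda(0)\|_{L^p(\PP)}\le C\lambda^{-1/2-\eps}$.
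\end{theorem}

Both theorems follow from a statement about Markov chains.

\begin{definition}[Elliptic chain]\label{def:chain}
Let the $\omega_z$ be i.i.d. An \emph{elliptic chain} is a measurable family of Markov kernels
$K^\omega$ on $\R^d$, covariant under $\Z^d$-translations, such that the following hold for some
$\rho\ge1$ and $\kappa>0$.
\begin{enumerate}[label=\textup{(K\arabic*)}]
\item $K^\omega(x,\cdot)$ depends only on the variables in $[x]+Q_\rho$, and is carried by points
with sites in $[x]+Q_\rho$.
\item $\kappa K^{\omega'}(x',\cdot)\le K^\omega(x,\cdot)$ for all $\omega,\omega'$ whenever
$[x]=[x']$. From any $x$ and in any medium, each nearest neighbour of $[x]$ is visited within two
steps with probability at least $\kappa$.
\item Under $P$, the law of $([X_n])_{n\ge0}$ is invariant under signed permutations.
\end{enumerate}
\end{definition}

\begin{theorem}[Central estimate]\label{thm:central}
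Let $d\ge2$ and $1<\zeta<\min\{2,2d/3\}$. Every elliptic chain satisfies
\begin{equation}\label{eq:central}
 P(\sigma_R\le n)\le C\exp\bigl(-c\,(R^\zeta/n)^{1/(\zeta-1)}\bigr)\qquad\text{for all }R,n\ge1 .
\end{equation}
\end{theorem}

\begin{remark}[Lattice walks]\normalfont
A nearest-neighbour walk in a uniformly elliptic i.i.d.\ environment with cubic symmetry in law is
an elliptic chain. For $d\ge3$ it therefore obeys \eqref{eq:main}. Consequently its annealed rate
function \cite{Varadhan} is at least $c|v|^{2+\eps}$. The behaviour of this function at the origin
is studied in \cite{RRSW}.
\end{remark}

\begin{remark}[The oscillatory problem]\normalfont
Let $u^\eps$ solve
\[
 \partial_tu^\eps+\eps^{2-\zeta}\bigl(-a(x/\eps):D^2u^\eps+\eps^{-1}b(x/\eps)\cdot\nabla u^\eps\bigr)=0
\]
with bounded continuous initial datum $u_0$. Then
$u^\eps(t,0)=E^\omega_0u_0(\eps Z_{t/\eps^\zeta})$. For $d\ge3$ and $0<\zeta<2$ this tends to
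$u_0(0)$ almost surely. Hence no effective equation can appear at a power-law time scale shorter
than the diffusive one.
\end{remark}

\section{Influences and self-averaging}

\subsection{Conventions}

Until the proof of Theorem~\ref{thm:central} is complete, $X$ is a fixed elliptic chain. A step from
$x$ \emph{reads} the variables in $[x]+Q_\rho$. By (K2), $K^\omega(x,\cdot)$ has a density with
respect to $K^{\omega^0}([x],\cdot)$, where $\omega^0$ is a fixed medium. The density of a finite
path is a product of such factors, and depends only on the variables that the path reads. This has
two consequences.
\begin{enumerate}[label=(F\arabic*)]
\item Given the path up to a stopping time and the variables it has read, the unread variables are
independent and have their original law.
\item Two finite paths that read disjoint sets of variables have the same averaged joint density
whether they are run in one medium or in two independent media.
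\end{enumerate}

Before each step the chain is killed with probability $\lambda\in[0,\frac12]$, independently of
everything else. Thus $P(\tau\ge n)=(1-\lambda)^n$, and the chain is \emph{alive} at time $n$ if
$n\le\tau$. All filtrations record whether killing has occurred. The function
\[
 q(s)=q_\lambda(s)=1-E(1-\lambda)^{\sigma_s}
\]
is nondecreasing in $s$, and increasing and concave in $\lambda$. Since $1\le\sigma_s<\infty$, there
is a unique $\lambda(s)\in(0,\frac12]$ with $q_{\lambda(s)}(s)=\frac12$. It is nonincreasing in $s$,
and concavity gives
\begin{equation}\label{eq:concave}
 q_\lambda(s)\ge\frac{\lambda}{2\lambda(s)}\qquad\text{for }\lambda\le\lambda(s).
\end{equation}
Let $\cG_s$ be generated by the path up to $\sigma_s\wedge\tau$ and the variables in $Q_{s+\rho}$.
The other variables are independent of $\cG_s$.

\subsection{The total influence}

An observable $f$ is \emph{simple} if $|f|\le1$ and $f$ is a complex function of
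$([X_\tau],m_\tau)$, where the memory $m_n\in\{1,\dots,5\}$ starts at $1$ and $m_n$ is a fixed
function of $(m_{n-1},[X_n])$. We set $F(\omega)=E^\omega_0f$ and
$\Inf_z=\EE|F(\omega)-F(\omega')|$, where $\omega'$ is $\omega$ with $\omega_z$ resampled.

\begin{lemma}[Total influence]\label{lem:inf}
If $\lambda>0$ and $f$ is simple, then $\sum_z\Inf_z\le C\lambda^{-1/2}$.
\end{lemma}

\begin{proof}
Adjoin the memory to the state and write $K$ for the extended kernel in the medium $\omega$. A
\emph{class} $\mathfrak c$ is the set of states with a given site and memory. The comparison in (K2)
holds within each class. The function $u(x)=E^\omega_xf$ solves $u=\lambda f+(1-\lambda)Ku$. Let
$G(\mathfrak c)$ be the expected number of visits to $\mathfrak c$ up to time $\tau$, and let
$\Delta(\mathfrak c)^2$ be the infimum over $x\in\mathfrak c$ of the variance of $u$ under
$K(x,\cdot)$. The quadratic variation of the martingale associated with $f$ gives
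\begin{equation}\label{eq:qv}
 \sum_{\mathfrak c}G(\mathfrak c)=\lambda^{-1},\qquad
 (1-\lambda)\sum_{\mathfrak c}G(\mathfrak c)\Delta(\mathfrak c)^2\le1 .
\end{equation}
Let primes refer to a medium that differs from $\omega$ only at $z$. Then $K'=K$ except on the
classes with sites in $z+Q_\rho$, which we denote by $\mathfrak c\sim z$. For
$x,x'\in\mathfrak c$, subtracting the constant $Ku(x')$ and using (K2) gives
\[
 |(K'-K)u(x)|\le2\kappa^{-1}\int|u-Ku(x')|\,dK(x',\cdot).
\]
The resolvent identity therefore yields
\begin{equation}\label{eq:res}
 |F(\omega')-F(\omega)|\le2\kappa^{-1}\sum_{\mathfrak c\sim z}G'(\mathfrak c)\Delta(\mathfrak c).
\end{equation}

We claim that $G'\le CG$. Changing the kernel on one class at a time, we may assume that $K$ and $K'$
differ only on a class $\mathfrak c_0$. Fix $\mathfrak c$. For $x\in\mathfrak c_0$, let $e(x)$ be the
expected number of visits to $\mathfrak c$, and $k(x)$ the probability of being killed, before the
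next return to $\mathfrak c_0$. Each is a nonnegative constant plus the integral against
$K(x,\cdot)$ of a nonnegative function, and neither the constant nor the function changes when $K$
is replaced by $K'$. Hence $e'(x')/k'(x')\le\kappa^{-2}e(x)/k(x)$ for all $x,x'\in\mathfrak c_0$. If
$x_1,x_2,\dots$ are the successive visits to $\mathfrak c_0$ of a chain started there, the expected
number of visits to $\mathfrak c$ is $E\sum_ie(x_i)$, while $E\sum_ik(x_i)=1$. This number thus lies
between $\inf e/k$ and $\sup e/k$. The two chains agree until they reach $\mathfrak c_0$, so
$G'\le\kappa^{-2}G$, and the claim follows.

Summing \eqref{eq:res} over $z$ and applying the Cauchy--Schwarz inequality with \eqref{eq:qv}
completes the proof.
\end{proof}

\subsection{The self-averaging estimate}

\begin{lemma}[Self-averaging]\label{lem:self}
Let $\lambda>0$ and let $f$ be simple. Let $\sigma$ be a stopping time, and let $\cF$ be generated by
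the path up to $\sigma\wedge\tau$ and the variables it has read. If $\mu:\Z^d\to\mathbb C$ is
$\cF$-measurable, $\sum|\mu|\le1$ and $\max|\mu|\le\vartheta$ for a constant $\vartheta$, then
\[
 E\Bigl|\sum_y\mu(y)\bigl(F(\theta_y\omega)-\EE F\bigr)\Bigr|\le C\bigl(\vartheta\lambda^{-3/2}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
We use the interpolation of \cite{OSSS}. List the sites read by the path as $z_1,\dots,z_n$, in order
of first reading, with ties broken lexicographically. Then $En\le C/\lambda$. Let $\omega^{(i)}$ be
$\omega$ with the variables at $z_1,\dots,z_i$ replaced by independent copies, and put
$\tilde\omega=\omega^{(n)}$. Condition on the path and the values revealed just before $z_i$ is read.
This determines $z_i$ and the event $\{i\le n\}$. By (F1), $\omega^{(i-1)}$ then has law $\PP$, and
$\omega^{(i)}$ is obtained from it by resampling the variable at $z_i$. Therefore
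\begin{equation}\label{eq:osss}
 \sum_yE|F(\theta_y\omega)-F(\theta_y\tilde\omega)|
 \le E\sum_{i\le n}\sum_y\Inf_{z_i-y}\le C\lambda^{-3/2}.
\end{equation}
Also by (F1), $\tilde\omega$ has law $\PP$ and is independent of $\cF$.

Write $V_\mu(\omega)=\sum_y\mu(y)(F(\theta_y\omega)-\EE F)$, and suppose first that $\mu$ is
deterministic. For each $y$, run a chain from $y$ until it is killed. Let $f_y$ be the translated
observable and let $\tilde\omega^y$ be the medium resampled along this chain. Then
$V_\mu(\tilde\omega^y)$ is centered and independent of $f_y$, so \eqref{eq:osss} gives
\[
 \EE|V_\mu|^2=\sum_y\overline{\mu(y)}\,
 E\bigl[\overline{f_y}\,\bigl(V_\mu(\omega)-V_\mu(\tilde\omega^y)\bigr)\bigr]\le C\vartheta\lambda^{-3/2}.
\]
For random $\mu$, this bound applies to $V_\mu(\tilde\omega)$ conditionally on $\cF$, and
$E|V_\mu(\omega)-V_\mu(\tilde\omega)|\le C\vartheta\lambda^{-3/2}$ by \eqref{eq:osss}. This proves
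the lemma when $\vartheta\lambda^{-3/2}\le1$. Otherwise it is trivial.
\end{proof}

\section{Harnack inequalities for averaged solutions}

\subsection{Restarting in an independent medium}

In this section some variables may be \emph{frozen} at deterministic values, the others keeping their
i.i.d.\ law. We write $\bP_x,\bE_x$ for the resulting averaged law. Let $D\subset\Omega\subset\Z^d$,
and assume that $\lambda>0$ or that $\Omega$ is finite. A \emph{trajectory} is the chain stopped when
it is killed or leaves $\Omega$. An event $\cE$ is \emph{regular in $D$} if
$v(x)=P^\omega_x(\cE)$ satisfies
\begin{equation}\label{eq:regular}
 v(x)=\lambda f([x])+(1-\lambda)K^\omega v(x)\qquad\text{for }[x]\in D
\end{equation}
with some $f:\Z^d\to[0,1]$. In all our applications this holds because deleting a first step from $D$
does not affect $\cE$. By (K2), the values of $v$ at two points with the same site in $D$ are
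comparable. Chaining through nearest neighbours gives
\begin{equation}\label{eq:local}
 v(x')\le Cv(x)\qquad\text{if }|[x']-[x]|\le2\rho\text{ and }[x]+Q_{3\rho}\subset D .
\end{equation}
Let $\Psi(p)=p\log^2(e^2/p)$. This function is increasing on $[0,1]$, and $\Psi(p)\le C\sqrt p$.

\begin{lemma}[Restart inequality]\label{lem:restart}
Let $\cE$ be regular in $D$. Let $\cE'$ be an event such that, for every trajectory in $\cE'$, each
final segment starting in $D$ belongs to $\cE$. Let $\sigma$ be a stopping time with
$[X_n]+Q_{3\rho}\subset D$ for $n\le\sigma\wedge\tau$. Let $\cA\subset\{\sigma\le\tau\}$ be an event
determined at time $\sigma$, on which $[X_\sigma]$ takes at most $n_*$ values. Then
\[
 \bE_x\bigl[\bP_{[X_\sigma]}(\cE');\,\cA\bigr]\le C\log(en_*)\,\Psi\bigl(\bP_x(\cE)\bigr).
\]
\end{lemma}

This is not an instance of the Markov property, since on the left the medium is sampled afresh at time
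$\sigma$.

\begin{proof}
\emph{Step 1: posterior maxima.} This step is a version of \cite[Lemma~6.1]{OAI1}. Let $M_n(z)$ be the
$\bP_x$-probability of $\cA\cap\{[X_\sigma]=z\}$ given the path up to time $n$. Set
\[
 W_n=\sum_z\max_{m\le n}M_m(z),\qquad W_{-1}=0,\qquad h=\log(en_*).
\]
A supermartingale with values in $[0,1]$ that starts at $p$ exceeds a level $u$ with probability at
most $p/u$. Its supremum thus has mean at most $p\log(e/p)$. Hence, given the path up to a stopping
time $n$, the mean of $W_\infty-W_{n-1}$ is at most $\sum_zM_n(z)\log(e/M_n(z))\le h$. Apply this,
with Markov's inequality, at the first time when $W_n>2hj$. Induction on $j$ gives
\begin{equation}\label{eq:W}
 \bP_x(W_\infty>2hj)\le2^{-j},\qquad j=0,1,2,\dots
\end{equation}

\emph{Step 2: transfer at the first contact.} Fix $z$. Let $X'$ be a trajectory from $z$ in an
independent medium with the same frozen variables. Let $n_z$ be the first time at which $[X_n]$ is
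within distance $2\rho$ of a site of $X'$. On $\cA\cap\{[X_\sigma]=z\}$ we have $n_z\le\sigma$. Given
$X'$, the time $n_z$ is a stopping time, so
\[
 \bP_x(\cA,[X_\sigma]=z)\,\bP_z(\cE')
 =\bE\bigl[M_{n_z}(z);\ n_z\le\sigma\wedge\tau,\ X'\in\cE'\bigr].
\]
The integrand is a fixed function of $(X_0,\dots,X_{n_z})$ and $X'$, and these two paths read disjoint
sets of variables. By (F2), we may evaluate the expectation with both chains in the same medium,
conditionally independent given that medium.

Now bound $M_{n_z}(z)$ by $\sup_nM_n(z)$, and condition on $\omega$ and $X$. By the Markov property and
\eqref{eq:local}, the probability that $X'$ belongs to $\cE'$ and comes within distance $2\rho$ of
$\{[X_n]:n\le\sigma\wedge\tau\}$ is at most $CV$, where $V=\max_{n\le\sigma\wedge\tau}v(X_n)$. Summing
over $z$, we obtain
\[
 \bE_x\bigl[\bP_{[X_\sigma]}(\cE');\cA\bigr]\le C\,\bE_x[W_\infty V].
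\]

\emph{Step 3: conclusion.} Let $p=\bP_x(\cE)$. By \eqref{eq:regular}, $v(X_n)\one_{n\le\tau}$ is a
supermartingale in each medium up to time $\sigma$. Hence $\bE_xV\le p\log(e/p)$, which settles the case
$p=0$. Since $V\le1$, \eqref{eq:W} gives
$\bE_x[W_\infty V]\le2hj\,\bE_xV+4h2^{-j}$ for every $j$. Take $j=\lceil\log_2(2/p)\rceil$.
\end{proof}

\subsection{Spreading the starting point}

\begin{lemma}[Weak Harnack inequality]\label{lem:harnack}
For every $\eps\in(0,1)$ there is an integer $k$ with the following property. Let $\ell$ be a large
integer with $q(\ell)\le\frac12$. There is a measure $\pi$ on $Q_{2k\ell}$, depending only on
$\eps,\ell,\lambda$, with
\[
 \tfrac12\le\sum_y\pi(y)\le1,\qquad \max_y\pi(y)\le\ell^{-d+\eps},
\]
such that
\begin{equation}\label{eq:harnack}
 \sum_y\pi(y)\,\bP_{z+y}(\cE)\le C(\log\ell)^2\,\bP_z(\cE)^{2^{-k}}
\end{equation}
whenever $z+Q_{2k\ell}$ lies in $D$ and contains no frozen variable, and $\cE$ is regular in $D$ and
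stable under taking final segments.
\end{lemma}

\begin{proof}
Let $h$ be uniform on $\{1,\dots,\ell\}$ and independent of the chain. Let $Y$ have the law of
$[X_{\sigma_h}]$ under $P$, conditioned on $\sigma_h\le\tau$. This event has probability at least
$\frac12$. The law of $Y$ has cubic symmetry, $|Y|\le\ell+\rho$, and $P(|Y|=n)\le2\rho/\ell$ for all $n$.
Let $S_m$ be a sum of $m$ independent copies of $Y$.

Apply Lemma~\ref{lem:restart} at the exit time of a cube of radius $h$ and average over $h$. With
Jensen's inequality, this shows that $u_m=E\,\bP_{z+S_m}(\cE)$ satisfies
$u_{m+1}\le C\log\ell\,\sqrt{u_m}$ for $m<k$. Thus \eqref{eq:harnack} holds with the law of $S_k$ in
place of $\pi$. We let $\pi$ be the restriction of this law to the set of its atoms of mass at most
$\ell^{-d+\eps}$. It remains to choose $k$ so that $\pi$ has mass at least $\frac12$.

Let $\Ent$ denote Shannon entropy. If $U_2$ is independent of the pair $(U_1,U_3)$, then
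\begin{equation}\label{eq:ruzsa}
 \Ent(U_1-U_2)+\Ent(U_2-U_3)\ge\Ent(U_1-U_3)+\Ent(U_1-U_2\mid U_1,U_3)=\Ent(U_1-U_3)+\Ent(U_2).
\end{equation}
This is Ruzsa's triangle inequality; as noted in \cite{GMT}, $U_1$ and $U_3$ may be dependent. Let
$S^1,\dots,S^d$ be independent copies of $S_m$, and let $O_i$ change the sign of the $i$th coordinate.
Take $U_1=\sum_iS^i$ and $U_3=\sum_iO_iS^i$. Both have the law of $S_{dm}$, and we take $U_2$ with the
same law. Since $U_1-U_3=2(S^1_1,\dots,S^d_d)$, symmetry and \eqref{eq:ruzsa} give
\begin{equation}\label{eq:ent}
 d\,\Ent\bigl((S_m)_1\bigr)\le2\Ent(S_{2dm})-\Ent(S_{dm}).
\end{equation}
The event $|Y_1|=|Y|$ has probability at least $1/d$, and conditionally on it $Y_1$ has atoms of mass at
most $2d\rho/\ell$. Conditioning on the set of summands for which it occurs, we get
\[
 \Ent\bigl((S_m)_1\bigr)\ge\bigl(1-(1-1/d)^m\bigr)\log\ell-C .
\]
Fix an integer $I$ and put $k=d\,2^{2I}$. The entropy $\Ent(S_n)$ is nondecreasing in $n$, and is at most
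$d\log\ell+C_I$ for $n\le k$. Hence $\Ent(S_{2dm})-\Ent(S_{dm})\le(d\log\ell+C_I)/I$ for some $m=2^i$ with
$I\le i<2I$. If $I$ and then $\ell$ are large, \eqref{eq:ent} yields $\Ent(S_k)\ge(d-\eps/3)\log\ell$.

There are at most $\ell^{d-\eps}$ discarded atoms. If their total mass is $p$, then
$\Ent(S_k)\le(d-p\eps)\log\ell+C_I$. Thus $p\le\frac12$ for large $\ell$.
\end{proof}

\subsection{Killing and covering estimates}

\begin{lemma}\label{lem:kill}
Let $\lambda>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\ell\ge4\rho$ and $A\ge1$,
\[
 P(\sigma_A\le\tau)\le\exp\Bigl(-c\Bigl\lfloor\frac A{4\ell}\Bigr\rfloor\frac{q(\ell)^2}{\log^2(e/\lambda)}\Bigr).
\]
\item For $2\le w\le N$, the expected number of $z\in\lfloor w\rfloor\Z^d\cap Q_{2N}$ such that the chain
visits $z+Q_w$ while alive is at most $C(\log N)^3/q(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Condition on $\cG_s$, on the event $\sigma_s\le\tau$, and count time from $\sigma_s$. Take
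$D=\Omega=Q_{s+4\ell}$. Let $\cE=\cE'$ be the event of being killed before leaving $\Omega$, and let $p$ be
its conditional probability. Put $n=\lceil1/\lambda\rceil$, $\sigma=\sigma_{s+2\ell}\wedge n$ and
$\cA=\{\sigma_{s+2\ell}\le n\wedge\tau\}$. Since $\tau<n$ with probability at least $\frac12$, the event
$\sigma_{s+2\ell}>n$ has probability at most $2p$. So $\cA$ has probability at least $1-3p$. On $\cA$, the
cube $[X_\sigma]+Q_{\ell+\rho}$ lies in $\Omega$ and contains no frozen variable, whence
$\bP_{[X_\sigma]}(\cE)\ge q(\ell)$. Lemma~\ref{lem:restart}, with $n_*\le(C/\lambda)^d$, gives
$q(\ell)(1-3p)\le C\log(e/\lambda)\sqrt p$. Thus $p\ge c\,q(\ell)^2/\log^2(e/\lambda)$. Iterate over
$s=0,4\ell,8\ell,\dots$

(b) Take $D=\Omega=\Z^d$ and $\cE=\cE'=\{[X_\tau]\in z+Q_{2w}\}$, and put $p_z=P(\cE)$.
Lemma~\ref{lem:restart}, at the hitting time $\sigma$ of $z+Q_w$, gives
$q(w)P(\sigma\le\tau)\le C\log N\,\Psi(p_z)$. We have $\sum_zp_z\le C$. Treating the terms with
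$p_z<N^{-2d}$ separately, we get $\sum_z\Psi(p_z)\le C(\log N)^2$.
\end{proof}

\section{Loss of memory and the central estimate}

\subsection{Good scales}

Fix $1<\zeta<\min\{2,2d/3\}$. The main task is to prove that
\begin{equation}\label{eq:goal}
 \sup_{s\ge1}s^\zeta\lambda(s)<\infty .
\end{equation}
Suppose that this fails. Then there are arbitrarily large integers $N$ at which $n^\zeta\lambda(n)$ is at
least $1$ and is maximal among the integers $n\le N$. For these $N$,
\begin{equation}\label{eq:record}
 \lambda(N)\ge N^{-\zeta},\qquad \lambda(s)\le4(N/s)^\zeta\lambda(N)\quad(1\le s\le N).
\end{equation}
All asymptotic statements below refer to $N\to\infty$ along this sequence. A quantity is
\emph{negligible} if it is $O((\log N)^{-B})$ for every $B$. Since $\zeta<2d/3$, we can fix
$\delta\in(0,1)$ such that, with $\eps=\delta/12$,
\begin{equation}\label{eq:delta}
 (1-\delta)(d-\eps)>3\zeta/2 .
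\end{equation}
Let $k$ be given by Lemma~\ref{lem:harnack} for this $\eps$, and set
\[
 w=N^{1-\delta},\quad r=N^{1-\delta/4},\quad
 \Theta=e^{(\log N)^{1/2}},\quad \Gamma=e^{(\log N)^{1/4}},\quad R_j=r\Theta^j .
\]
Let $J$ be the largest index with $R_J\le N/2$, so that $J\sim\frac\delta4(\log N)^{1/2}$. Let $\cE_R$ be
the event that the chain, without killing, does not visit $Q_{20w}$ between the times $\sigma_r$ and
$\sigma_R$. An index $1\le j<J$ is \emph{good} if
\[
 P(\cE_{R_{j+1}})\ge\bigl(1-(\log N)^{-1/4}\bigr)P(\cE_{R_j}).
\]

\begin{lemma}[Most scales are good]\label{lem:good}
There is $C_1$ such that $P(\cE_{N/2})\ge(\log N)^{-C_1}$. All but $o(J)$ indices are good.
\end{lemma}

\begin{proof}
First take $\lambda=\lambda(N)$. Then $\sigma_N\le\tau$ with probability $\frac12$, and
$q(w)\ge\frac18(w/N)^\zeta$ by \eqref{eq:concave} and \eqref{eq:record}. By Lemma~\ref{lem:kill}(b) and
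Markov's inequality, with probability at least $\frac14$ the path up to $\sigma_N$ is covered by
$C(N/w)^\zeta(\log N)^3$ cubes of radius $w$. This last statement does not involve killing.

Now take $\lambda=0$, $D=Q_r$, $\Omega=Q_{N/2}$ and $\ell=\lfloor r/2k\rfloor$ in
Lemma~\ref{lem:harnack}. For a path covered as above, the set of $y$ such that its translate by $y$ visits
$Q_{20w}$ has $\pi$-measure at most
\[
 Cr^{-d+\eps}w^d(N/w)^\zeta(\log N)^3\le CN^{\eps-\delta(3d/4-\zeta)}(\log N)^3=o(1),
\]
because $3d/4-\zeta>d/12$. For $|y|\le r$ the translated path leaves $\Omega$. By stationarity, the left
side of \eqref{eq:harnack}, with $z=0$ and $\cE=\cE_{N/2}$, is therefore at least $\frac18-o(1)$. This
proves the first assertion. Since $P(\cE_R)$ is nonincreasing in $R$, the number of indices that are not
good is at most $C_1(\log N)^{1/4}\log\log N=o(J)$.
\end{proof}

\subsection{Loss of memory}

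Fix a good index $j$. Write $R=R_j$ and $R^+=R_{j+1}$, and choose
\begin{equation}\label{eq:A}
 A\in[\Gamma R,\,R^+/\Gamma],\qquad\lambda=\lambda(A)\ge N^{-\zeta}.
\end{equation}
All estimates will be uniform in $j$ and $A$. Since $q(A)=\frac12$, Lemma~\ref{lem:kill}(a) shows that
\begin{equation}\label{eq:small}
 q(\ell)\le C(\ell/A)^{1/2}\log N\quad(4\rho\le\ell\le A/4),\qquad
 P(\sigma_{R^+}\le\tau)\le e^{-c\Gamma/(\log N)^2}.
\end{equation}
For a chain started at $y\in\Z^d$, a \emph{return} is a visit to $y+Q_{20w}$ after leaving $y+Q_r$. Let
$\cB_y$ be the event that the chain leaves $y+Q_R$ alive and without a previous return. Let
$\cB^+_y\subset\cB_y$ require in addition that there is no return up to time $\tau$. Put $p=P(\cB_0)$ and
$p^+=P(\cB^+_0)$. Then
\[
 p\ge P(\cE_R)-q(R),\qquad p-p^+\le P(\cE_R\setminus\cE_{R^+})+P(\sigma_{R^+}\le\tau).
\]
By \eqref{eq:small}, Lemma~\ref{lem:good} and the goodness of $j$,
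\begin{equation}\label{eq:p}
 p\ge\tfrac12(\log N)^{-C_1},\qquad p-p^+=o(p).
\end{equation}
Define
\[
 g(x)=\prod_{i=1}^d\cos\frac{x_i}A,\qquad
 \nu=E\bigl[g([X_\tau])\mid\cB_0^+\bigr],\qquad
 U_s=E\bigl[g([X_\tau])\mid\cG_s\bigr].
\]
For a random walk with independent symmetric steps, the conditional expectation of $g([X_\tau])$ would be
a fixed multiple of the current value of $g$. The next lemma recovers enough of this property.

\begin{lemma}[Loss of memory]\label{lem:memory}
For every $s_0\in[A\Gamma^{-1/2},A/2]$ there are $s\in[s_0,2s_0]$ and a random variable $g_s$, lying between
the minimum and the maximum of $g$ on $\{s_0\le|x|\le2s_0\}$, such that
\[
 E\bigl[\,|U_s-\nu g_s|;\ \sigma_s\le\tau\bigr]=o(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a quiet window.} The interval $[s_0,2s_0]$ contains at least $\lfloor\Gamma^{1/2}/2\rfloor$
consecutive windows $[s,s+2R]$. Since $U$ is a bounded martingale and $q$ is monotone, we can choose one on
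which
\begin{equation}\label{eq:quiet}
 E|U_{s+2R}-U_s|\quad\text{and}\quad q(s+2R)-q(s)\quad\text{are negligible.}
\end{equation}
Put $s'=s+20w$ and $x_*=[X_{\sigma_{s'}}]$. Let $\cQ$ be the event that $\sigma_{s'+w}\le\tau$ and
$[X_n]\in x_*+Q_{7w}$ for $\sigma_{s'}\le n<\sigma_{s'+w}$. On $\cQ$ the chain enters unexplored territory
by a short path.

\emph{Step 2: short crossings are not too rare.} Condition on $\cG_s$, on the event $\sigma_s\le\tau$. We
apply Lemma~\ref{lem:restart} with $D=Q_{s'}$, $\Omega=Q_{s'+w}$, $\cE=\cQ$, $\sigma=\sigma_{s'-w}$ and
$\cA=\{\sigma\le\tau\}$. The event $\cE'$ is that the trajectory leaves $\Omega$ alive and its sites have
diameter at most $7w$. For $z=[X_\sigma]$, the cube $z+Q_{3w+\rho}$ contains no frozen variable. By (K3) and
$q(3w)\le\frac12$, the chain from $z$ leaves $z+Q_{3w}$ alive through any prescribed face with probability at
least $1/(4d)$. Choosing the outward face in a coordinate that realizes $|z|$, we get
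$\bP_z(\cE')\ge1/(4d)$. Consequently
\begin{equation}\label{eq:quick}
 P(\cQ\mid\cG_s)\ge c(\log N)^{-2}\quad\text{on}\quad
 \mathcal D=\bigl\{P(\sigma_{s'-w}\le\tau\mid\cG_s)\ge\tfrac12\bigr\}.
\end{equation}
By \eqref{eq:quiet}, $\{\sigma_s\le\tau\}\setminus\mathcal D$ has negligible probability.

\emph{Step 3: comparison with a spread starting point.} Let $\cF$ be generated by the path up to
$\sigma_{s'}\wedge\tau$ and the variables it has read. On $\{\sigma_{s'}\le\tau\}$ put $Q_*=x_*+Q_{10w}$. On
the complementary event put $Q_*=\emptyset$, and let all measures and weights below vanish. Let $\cH$ be
generated by $\cF$ and the variables outside $Q_*$. Then $\cG_s\subset\cH$. By (F1), conditioning on $\cH$
produces a partially frozen medium in which no variable of $Q_*\setminus Q_{s'+\rho}$ is frozen. We write
$\bP$ for the corresponding law.

Let $\pi$ be given by Lemma~\ref{lem:harnack} with $\ell=\lfloor w/4k\rfloor$, and set
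\[
 \mu(y)=E\bigl[\pi\bigl(y-[X_{\sigma_{s'+w}}]\bigr)\one_\cQ\bigm|\cH\bigr],\qquad
 \|\mu\|=\sum_y\mu(y).
\]
The crossing that defines $\cQ$ reads only variables in $Q_*$, so $\mu$ is $\cF$-measurable. It is carried by
$x_*+Q_{8w}$, and
\begin{equation}\label{eq:mu}
 \max\mu\le Cw^{-d+\eps},\qquad\tfrac12P(\cQ\mid\cH)\le\|\mu\|\le1 .
\end{equation}

Take $D=\Omega=x_*+Q_{2r}$, and let $\varsigma$ denote the exit time from $\Omega$. For our chain, this means
the first exit after $\sigma_{s'}$. Define two measures on exit points:
\[
 \alpha(S)=P(\varsigma\le\tau,\,X_\varsigma\in S\mid\cH),\qquad
 \beta(S)=\sum_y\mu(y)\bP_y(\varsigma\le\tau,\,X_\varsigma\in S).
\]
On $\cQ$, the cube $[X_{\sigma_{s'+w}}]+Q_{2k\ell}$ lies in $Q_*\setminus Q_{s'+\rho}$, so
Lemma~\ref{lem:harnack} applies at its centre. Next use Jensen's inequality and Lemma~\ref{lem:restart}, at the
exit time of $Q_{s'+w}\cap(x_*+Q_{7w})$ and with $\cA=\cQ$. We obtain
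\[
 \beta(S)\le C(\log N)^3\,\alpha(S)^{2^{-k-1}}\qquad\text{for every Borel set }S .
\]
By (K2), $\alpha$ and $\beta$ have jointly measurable densities with respect to the fixed measure
$\sum_zK^{\omega^0}(z,\cdot)$. Let $S_0$ be the set where the density of $\beta$ exceeds $\Lambda$ times that of
$\alpha$. Then $\alpha(S_0)\le1/\Lambda$. Taking for $\Lambda$ a sufficiently large fixed power of $\log N$, we
get
\begin{equation}\label{eq:dom}
 \beta\le\Lambda\alpha\ \text{ outside }S_0,\qquad\beta(S_0)\le(\log N)^{-C_1-3}.
\end{equation}

\emph{Step 4: a weight that erases the past.} Let $\mu(y)>0$. At time $\varsigma$, a chain from $y$ has left
$y+Q_r$ but not $y+Q_R$. Let $\cB'_y$ be the event that it is then alive and has made no return. For the part of
a path after $\varsigma$, let $\cC_y$ be the event that it leaves $y+Q_R$ alive before visiting $y+Q_{20w}$. Let
$\cC^+_y\subset\cC_y$ require that it does not visit $y+Q_{20w}$ up to time $\tau$. Then
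$\cB_y=\cB'_y\cap\cC_y$ and $\cB^+_y=\cB'_y\cap\cC^+_y$.

The measures $\beta_y=\mu(y)\bP_y(\cB'_y,X_\varsigma\in\cdot)$ satisfy $\sum_y\beta_y\le\beta$. Let
$\phi_y=d\beta_y/d\alpha$ outside $S_0$ and $\phi_y=0$ on $S_0$. For our chain, set
\[
 \Phi=\sum_y\phi_y(X_\varsigma)\one_{\cC_y},\qquad
 \Phi^+=\sum_y\phi_y(X_\varsigma)\one_{\cC^+_y},
\]
both being zero if $\varsigma>\tau$. By \eqref{eq:dom}, $0\le\Phi^+\le\Phi\le\Lambda$. The functions $\phi_y$
depend only on $\cF$ and the variables in $x_*+Q_{2r+\rho}$, and the events $\cC_y$ are decided by time
$\sigma_{s+2R}$. Hence $\Phi$ is $\cG_{s+2R}$-measurable.

Let $\psi_y$ be any of $\one_{\cC_y}$, $\one_{\cC^+_y}$ and $\one_{\cC^+_y}g([X_\tau])$. Since
$Q_*+Q_\rho\subset y+Q_{20w}$, the function $x\mapsto E^\omega_x\psi_y$ does not depend on the variables in
$Q_*$, and is $\cH$-measurable. The Markov property at $\varsigma$, applied to our chain and to the chains from
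the points $y$, gives
\begin{align*}
 E\Bigl[\sum_y\phi_y(X_\varsigma)\psi_y\Bigm|\cH\Bigr]
 &=\sum_y\int_{S_0^c}E^\omega_x\psi_y\,\beta_y(dx)\\
 &=E\Bigl[\sum_y\mu(y)E^\omega_y\bigl[\one_{\cB'_y}\psi_y\bigr]\Bigm|\cH\Bigr]+O\bigl((\log N)^{-C_1-3}\bigr).
\end{align*}

We evaluate the last sum by Lemma~\ref{lem:self}. Write $g(x)=2^{-d}\sum_\xi e^{i\xi\cdot x}$, with
$\xi\in\{\pm1/A\}^d$. The observables $\one_{\cB_0}$, $\one_{\cB^+_0}$ and
$\one_{\cB_0^+}e^{i\xi\cdot[X_\tau]}$ are simple. Their means are $p$, $p^+$ and, by (K3), $p^+\nu$. For the
last one we use the weights $\mu(y)e^{i\xi\cdot y}$. By \eqref{eq:delta}, \eqref{eq:A} and \eqref{eq:mu}, the
error in Lemma~\ref{lem:self} is at most
\begin{equation}\label{eq:crucial}
 C\bigl(w^{-d+\eps}N^{3\zeta/2}\bigr)^{1/2}\le CN^{-c}.
\end{equation}
Moreover $|g(y)-g(x_*)|\le Cw/A\le CN^{-c}$ when $\mu(y)>0$. Therefore
\[
 E[\Phi\mid\cH]=p\|\mu\|+e_1,\quad E[\Phi^+\mid\cH]=p^+\|\mu\|+e_2,\quad
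 E\bigl[\Phi^+g([X_\tau])\mid\cH\bigr]=p^+\nu\|\mu\|g(x_*)+e_3,
\]
where $e=|e_1|+|e_2|+|e_3|$ satisfies $Ee\le C(\log N)^{-C_1-3}$.

\emph{Step 5: conclusion.} Since $|g|\le1$, $\Phi^+\le\Phi$ and $U_s$ is $\cH$-measurable, Step~4 gives
\[
 \Bigl|E\bigl[\Phi\,(g([X_\tau])-U_s)\mid\cH\bigr]-p\|\mu\|\bigl(\nu g(x_*)-U_s\bigr)\Bigr|
 \le2(p-p^+)\|\mu\|+2e .
\]
On the other hand, the measurability of $\Phi$ implies
\[
 \bigl|E\bigl[\Phi\,(g([X_\tau])-U_s)\mid\cG_s\bigr]\bigr|\le\Lambda\,E\bigl[\,|U_{s+2R}-U_s|\mid\cG_s\bigr].
\]
On $\mathcal D$, define $g_s=E[\,\|\mu\|g(x_*)\mid\cG_s]/E[\,\|\mu\|\mid\cG_s]$, and give $g_s$ any admissible value
elsewhere. The denominator is at least $c(\log N)^{-2}$ by \eqref{eq:quick} and \eqref{eq:mu}. Combining the last
two displays, we find
\[
 E\bigl[\,|U_s-\nu g_s|;\mathcal D\bigr]
 \le2\,\frac{p-p^+}p+\frac{C(\log N)^2}{p}\bigl(\Lambda E|U_{s+2R}-U_s|+Ee\bigr).
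\]
The right side is $o(1)$ by \eqref{eq:p} and \eqref{eq:quiet}.
\end{proof}

\begin{lemma}[Diffusive scaling on good scales]\label{lem:scaling}
Fix $M\ge2$. For large $N$, every $A$ as in \eqref{eq:A} satisfies
\[
 \lambda(A/M)\ge\frac{M^2}{70d}\,\lambda(A).
\]
\end{lemma}

\begin{proof}
Put $\bar g=Eg([X_\tau])$. For $s$ as in Lemma~\ref{lem:memory},
\[
 \bar g=E\bigl[g([X_\tau]);\tau<\sigma_s\bigr]+\nu E[g_s;\sigma_s\le\tau]+o(1).
\]
We use this three times, together with $|\nu|\le1$ and the bound $1-\frac d2|x|^2/A^2\le g(x)\le1$ for
$|x|\le A$.

For $s_0=A\Gamma^{-1/2}$, we have $q(s)=o(1)$ by \eqref{eq:small}. Hence $\bar g=\nu+o(1)$.

For $s_0=A/2$, we have $0\le g_s\le\cos\frac12$ and $q(s)\le\frac12$. Hence
$\bar g\le\frac12(1+\cos\frac12)+o(1)$, and $1-\nu\ge\frac1{17}$ for large $N$.

For $s_0=A/M$, we get $\bar g\ge q(s)+\nu(1-q(s))-2d/M^2-o(1)$. Hence $q(s)(1-\nu)\le2d/M^2+o(1)$.

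It follows that $q(A/M)\le q(s)\le35d/M^2$, and \eqref{eq:concave} gives the claim.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Choose $M$ so large that $\zeta_1=2-\log(70d)/\log M>\zeta$. For a good $j$, apply Lemma~\ref{lem:scaling} to all
$A=R_{j+1}\Gamma^{-1}M^{-i}$, $i\ge0$, with $A\ge\Gamma R_j$. Since $\log\Gamma=o(\log\Theta)$ and
$\lambda(\cdot)$ is nonincreasing, this gives $\lambda(R_j)\ge\Theta^{\zeta_1-o(1)}\lambda(R_{j+1})$. For the other
indices we use monotonicity. By Lemma~\ref{lem:good},
\[
 \lambda(r)\ge(N/r)^{\zeta_1-o(1)}\lambda(N),
\]
which contradicts \eqref{eq:record}. Thus \eqref{eq:goal} holds for every admissible exponent.

Apply it with an admissible $\zeta'>\zeta$. For $\lambda\in(0,\frac12]$ and $\ell=C\lambda^{-1/\zeta'}$ we then have
$q_\lambda(\ell)\ge\frac12$. Lemma~\ref{lem:kill}(a) gives
$E(1-\lambda)^{\sigma_R}\le C\exp(-cR\lambda^{1/\zeta})$, the logarithm being absorbed by the change of exponent.
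Hence
\[
 P(\sigma_R\le n)\le C\exp\bigl(2\lambda n-cR\lambda^{1/\zeta}\bigr).
\]
We may assume $R\le\rho n$. The choice $\lambda=(c'R/n)^{\zeta/(\zeta-1)}$, with $c'$ small, proves
\eqref{eq:central}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_0=0$ and $X_n=Z_{t_n}$, where $t_{n+1}$ is the first exit time after $t_n$ from the Euclidean ball of radius $d$
centred at $[X_n]$. We use the classical two-sided Poisson kernel estimate \cite{Serrin}; see also \cite{HS}. Under
the bounds of Assumption~\ref{ass:1}, it states that the exit distribution of this ball, from any point within
Euclidean distance $\sqrt d/2$ of the centre, has a density with respect to surface measure that lies between two
positive constants depending only on $d,\gamma,\Lambda_0$.

This gives the first part of (K2). For $i\ne j$, the cells with sites $de_j\pm e_i$ and $-de_j$ meet the sphere of
radius $d$ about the origin in sets of positive area, which gives the second part. Conditions (K1) and (K3) follow
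from Assumptions~\ref{ass:1} and~\ref{ass:2}, since cell boundaries meet the spheres in null sets. Hence $X$ is an
elliptic chain.

Each step covers a Euclidean distance at least $1$, and the coefficients are bounded. So the conditional expectation
of $e^{-(t_{n+1}-t_n)}$ given the past is at most $e^{-c_0}$ for some $c_0>0$. With $n=\lceil2t/c_0\rceil$, it follows
that $P(t_n\le t)\le e^{-t}$. For $R\ge2d+2$,
\[
 P\Bigl(\sup_{s\le t}|Z_s|\ge R\Bigr)\le e^{-t}+P(\sigma_{R/2}\le n).
\]
Since $d\ge3$, Theorem~\ref{thm:central} applies with $1/(\zeta-1)=1+\eps$. Then
$(R^\zeta/t)^{1/(\zeta-1)}=(R^2/t)(R/t)^\eps\le R\le t$, and \eqref{eq:main} follows. Smaller values of $R$ are
covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cor}]
Let $1<\zeta<2$. For $R=ut^{1/\zeta}\le t$ with $u\ge1$, Theorem~\ref{thm:main} bounds the probability in
\eqref{eq:main} by $Ce^{-cu}$. For $R>t$, the same theorem at time $R$ bounds it by $Ce^{-cR}\le Ce^{-cu}$.
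Integration gives the moment bound, and the Borel--Cantelli lemma along dyadic times gives the almost sure limit.
Finally, It\^o's formula gives
\[
 \chi_\lambda(0)=\lambda\int_0^\infty e^{-\lambda t}E^\omega_0[\xi\cdot Z_t]\,dt,
\]
so the corrector estimate follows from the moment bound and Minkowski's inequality.
\end{proof}

\subsection{Restrictions}

The loss $t^{\eps}$ is not removed, so logarithmic superdiffusion is not excluded. Neither is subdiffusive behaviour,
and an invariance principle at arbitrary disorder in dimension three is not claimed. In the plane, the same reduction
and Theorem~\ref{thm:central} give $|Z_t|\le t^{3/4+o(1)}$, which we do not expect to be optimal.

\subsection*{Sharpness of the exponent and of the hypotheses}

For $d\ge3$ the exponent $1/2$ cannot be lowered. It is attained when $b=0$, and for small isotropic perturbations of
Brownian motion \cite{SZ}. Brownian motion also shows that $\eps$ cannot be negative in \eqref{eq:main}. A constant
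drift shows that some centering condition is needed, and the flows of \cite{ABK} show that independence cannot be
replaced by stationarity and symmetry alone. The threshold $d\ge3$ comes from \eqref{eq:crucial}: the condition
$\zeta<2d/3$ allows every $\zeta<2$ precisely when $d\ge3$.

\begin{thebibliography}{99}
\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi, Superdiffusion and anomalous regularization in
self-similar random incompressible flows, arXiv:2601.22142.
\bibitem{BLL} X.~Blanc, C.~Le Bris, P.-L.~Lions, On correctors for linear elliptic homogenization in the
presence of local defects: the case of advection--diffusion, J. Math. Pures Appl. 124 (2019) 106--122.
\bibitem{BSZ} E.~Bolthausen, A.-S.~Sznitman, O.~Zeitouni, Cut points and diffusive random walks in random
environment, Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003) 527--555.
\bibitem{BZ} E.~Bolthausen, O.~Zeitouni, Multiscale analysis of exit distributions for random walks in
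random environments, Probab. Theory Related Fields 138 (2007) 581--645.
\bibitem{BK} J.~Bricmont, A.~Kupiainen, Random walks in asymmetric random environments, Comm. Math. Phys.
142 (1991) 345--420.
\bibitem{GMT} B.~Green, F.~Manners, T.~Tao, Sumsets and entropy revisited, arXiv:2306.13403.
\bibitem{HM} J.~Huang, Y.~Ma, A two-dimensional structural local-defect theory for scalar non-divergence
advection--diffusion homogenization, arXiv:2607.02979.
\bibitem{HS} H.~Hueber, M.~Sieveking, Uniform bounds for quotients of Green functions on
$C^{1,1}$-domains, Ann. Inst. Fourier 32 (1982) 105--117.
\bibitem{KLO} T.~Komorowski, C.~Landim, S.~Olla, Fluctuations in Markov Processes, Springer, 2012.
\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, R.~Servedio, Every decision tree has an influential
variable, in: Proc. 46th IEEE Symposium on Foundations of Computer Science, 2005, pp.~31--39.
\bibitem{OAI1} OpenAI, A directional zero--one law under strict ellipticity, preprint, September 2026,
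\texttt{github.com/openai/math}.
\bibitem{OAI2} OpenAI, A directional zero--one law for finite-range-dependent random environments,
preprint, October 2026, \texttt{github.com/openai/math}.
\bibitem{PV} G.~C.~Papanicolaou, S.~R.~S.~Varadhan, Diffusions with random coefficients, in: Statistics
and Probability: Essays in Honor of C.~R.~Rao, North-Holland, 1982, pp.~547--552.
\bibitem{RRSW} A.~F.~Ram\'irez, L.~Rolla, C.~Sabot, W.~Weng, Local geometry of large deviations near the
origin of random walks in random environment, arXiv:2612.31284.
\bibitem{Ruzsa} I.~Z.~Ruzsa, Sumsets and entropy, Random Structures Algorithms 34 (2009) 1--10.
\bibitem{Sabot} C.~Sabot, Random Dirichlet environment viewed from the particle in dimension $d\ge3$,
Ann. Probab. 41 (2013) 722--743.
\bibitem{Serrin} J.~Serrin, On the Harnack inequality for linear elliptic equations, J. Analyse Math. 4
(1955/56) 292--308.
\bibitem{SZ} A.-S.~Sznitman, O.~Zeitouni, An invariance principle for isotropic diffusions in random
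environment, Invent. Math. 164 (2006) 455--567.
\bibitem{Varadhan} S.~R.~S.~Varadhan, Large deviations for random walks in a random environment, Comm.
Pure Appl. Math. 56 (2003) 1222--1245.
\bibitem{Zerner} M.~P.~W.~Zerner, A non-ballistic law of large numbers for random walks in i.i.d.\ random
environment, Electron. Comm. Probab. 7 (2002) 191--197.
\end{thebibliography}
\end{document}
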